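# Large entropy solutions for a non-isentropic gas between two pistons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Euler equations for an ideal polytropic gas confined between two moving pistons whose distance has finite variation. The initial density, the initial velocity and the piston velocities may have arbitrarily large total variation. If the adiabatic exponent $\gamma$ is close enough to $1$ and the initial temperature is close enough to a constant, then an entropy solution exists for all time, stays away from vacuum, and has uniformly bounded variation. Its sound waves eventually become as weak as the thermal perturbation. The same holds for large periodic data. This result of Nishida–Smoller type carries the isothermal double piston theorem of [Nishida and Smoller, J. Differential Equations 23 (1977), 244–269] over to the full system with $\gamma>1$.

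## 1. Introduction

In the Lagrangian mass coordinate, the flow of an inviscid gas in a tube is governed by

$$
v_t-u_x=0,\qquad u_t+p_x=0,\qquad \big(e+\tfrac12u^2\big)_t+(pu)_x=0, \tag{1.1}
$$

for $t>0$ and $0<x<1$. The unknowns are the specific volume $v$, the velocity $u$ and the temperature $\theta$. For an ideal polytropic gas with gas constant $1$, the pressure and the internal energy are

$$
p=\theta/v,\qquad e=\theta/(\gamma-1),\qquad \gamma>1 .
$$

The tube is closed by two pistons with given velocities, so we prescribe

$$
(v,u,\theta)|_{t=0}=(v_0,u_0,\theta_0),\qquad u(t,0)=u_L(t),\qquad u(t,1)=u_R(t). \tag{1.2}
$$

The distance between the pistons is

$$
\ell(t)=\int_0^1v_0\,dx+\int_0^t(u_R-u_L)\,ds .
$$

In this paper we solve the double piston problem (1.1)–(1.2) globally in time for large data. On the whole line, waves of different families eventually separate. Between two pistons they never do: each sound wave crosses the entropy profile infinitely often, and each shock alters that profile. This is why the usual interaction functionals give no global bound.

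We recall the related results. On the line, Glimm [6] constructed global solutions of small variation, and Nishida [14] removed the smallness for the isothermal gas. Nishida and Smoller [15] treated the isentropic system when the product of $\gamma-1$ and the total variation is small. Liu [10] and Temple [19] obtained such theorems for (1.1). Boundary value problems were studied in [16, 11]. In particular, Nishida and Smoller [16] solved the double piston problem for $\gamma=1$, with piston velocities of bounded variation and with $\ell$ bounded above and away from zero.

For pistons at rest, reflection turns (1.2) into a periodic problem. Periodic solutions of $2\times2$ systems were constructed by Glimm and Lax [7] for small amplitude, and by Frid [5] for large isentropic data with $\gamma$ near $1$. In the full system the sound waves resonate with the entropy wave [13]. Temple and Young [20] and Qu and Xin [17] obtained small entropy solutions on long but finite time intervals, and global existence for periodic data is recorded as open in [18]. More recently, Temple and Young [21] found time-periodic shock-free solutions in a closed tube, so the decay available for $2\times2$ systems fails for (1.1). We know of no global $BV$ theorem for large non-isentropic flows between two pistons.

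To state our results, put

$$
\varepsilon=\gamma-1,\qquad \zeta=\gamma^{-1}(\ln\theta+\varepsilon\ln v).
$$

Thus $\zeta$ is the physical entropy multiplied by $\varepsilon/\gamma$. An *entropy solution* is a function in $C([0,\infty);L^1)\cap L^\infty(0,\infty;BV)$, with $v$ and $\theta$ bounded away from zero, that satisfies (1.1) and $\zeta_t\ge0$ in distributions and takes the data (1.2) as traces.

**Theorem 1.1.** *Let $M\ge1$, and suppose that*

$$
\begin{gathered}
M^{-1}\le v_0\le M,\qquad \sup|u_0|+\mathrm{TV}(v_0,u_0)\le M,\\
M^{-1}\le \ell\le M,\qquad \sup(|u_L|+|u_R|)+\mathrm{TV}(u_L)+\mathrm{TV}(u_R)\le M .
\end{gathered}\tag{1.3}
$$

*There are positive constants $\delta_0$ and $C_1$, depending only on $M$, with the following property. If*

$$
\delta:=(\gamma-1)\big(1+\mathrm{TV}(\ell)\big)+\sup|\theta_0-1|+\mathrm{TV}(\theta_0)\le\delta_0, \tag{1.4}
$$

*then (1.1)–(1.2) has a global entropy solution such that, for all $t\ge0$,*

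$$
C_1^{-1}\le v\le C_1,\qquad \mathrm{TV}(v,u)(t)\le C_1,\qquad \sup|\theta(t)-1|+\mathrm{TV}(\theta)(t)\le C_1\delta . \tag{1.5}
$$

*Moreover, $\limsup_{t\to\infty}\mathrm{TV}(u,p)(t)\le C_1\delta$. If the pistons are at rest, then*

$$
\mathrm{TV}(u,p)(t)\le C_1\big((1+t)^{-1}+\delta\big)\qquad\text{for all }t\ge0. \tag{1.6}
$$

**Theorem 1.2.** *Let the initial data be $1$-periodic and satisfy the first line of (1.3) and (1.4), with variations taken over one period and $\mathrm{TV}(\ell)=0$. Then (1.1) has a global periodic entropy solution satisfying (1.5) and (1.6).*

**Remark 1.1.** The constant $M$ is arbitrary. The pistons may generate strong shocks at arbitrarily late times, and no compatibility condition is imposed. By [22], the theorems have equivalent Eulerian versions.

**Remark 1.2.** The solutions in [21] show that the left side of (1.6) need not tend to zero. We do not prove uniqueness. We also do not know whether the term $(\gamma-1)\mathrm{TV}(\ell)$, which bounds the work of the pistons, can be dropped from (1.4).

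We now describe the proof. Its plan comes from the work of Wan and Wang [23] on viscous heat-conducting flows in an annulus, which builds on [9]. One assumes a priori that the thermal variable is almost constant. The mechanical variables are then estimated as for an isothermal gas, with constants independent of $\gamma-1$. Finally, the assumption is recovered from the large heat capacity and the finite total entropy dissipation. Here Nishida's functional takes the place of the argument of Kanel′ used in [23].

Three difficulties are absent from [23].

1. Without viscosity, thermal errors of size $\delta$ per unit time accumulate in Nishida's functional. We offset them by the spreading of rarefactions, which gives a contraction at large amplitude (Lemma 2.5).
2. The solution need not decay, so the heating by shocks cannot be summed by means of a decay rate.
3. Without heat conduction, the entropy balance bounds the amount of heat left by shocks, but not its variation in $x$. Our main estimate (Lemma 2.9) bounds this variation by the entropy production. It rests on an $\ell^3$ norm that measures only those clusters of waves which are dense enough to matter.

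Several tools are borrowed. We use front tracking [3], with errors stored in stationary fronts, an idea related to [1]. We also use Liu's wave tracing [12], backward characteristics [7, 4], Lax's integrating factor [8], and a weighted form of Nishida's functional in the spirit of [2].

Section 2 contains the approximation scheme and the a priori estimates. Section 3 closes these estimates and proves the theorems.

**Notations.** We write $A\lesssim B$ or $A=O(B)$ when $|A|\le CB$ with $C$ depending only on $M$. We put $a^\pm=\max(\pm a,0)$. The jump $[f]$ is the right value minus the left value, and $\|\cdot\|_3$ is the $\ell^3$ norm of a sequence.

## 2. A priori estimates

Let

$$
c=\sqrt{\gamma p/v},\qquad \psi=\gamma^{-1/2}\int_1^p s^{-\frac{\gamma+1}{2\gamma}}\,ds,\qquad U=(u,\psi,\zeta).
$$

On bounded sets, $p,v,\theta,c$ are smooth functions of $(\psi,\zeta,\varepsilon)$ down to $\varepsilon=0$, where $\psi=\ln p$.

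A 3-wave moves to the right and has strength $a=[u+e^{\zeta/2}\psi]$. A 1-wave moves to the left and has strength $a=[u-e^{\zeta/2}\psi]$. Rarefactions have $a>0$ and shocks have $a<0$. Statements about 1-waves follow from those about 3-waves by the reflection $(x,u)\mapsto(-x,-u)$, so we usually give only the latter.

Across a shock with pressure ratio $e^\tau>1$, we have $[u]^2=-[p][v]$ and

$$
\frac{v_{\rm behind}}{v_{\rm ahead}}=\frac{2+\varepsilon+\varepsilon e^\tau}{\varepsilon+(2+\varepsilon)e^\tau}.
$$

Define Nishida's function $G$ by

$$
G\big(2\sinh\tfrac\tau2+\tau\big)=2\sinh\tfrac\tau2-\tau .
$$

Then $G'=\tanh^2(\tau/4)$. Hence $G$ is convex, and on a bounded interval $G(s)\asymp s^3$ and $0\le G'\le\rho_0<1$. The jump across a 3-wave with state $U_*$ ahead of it is

$$
\Phi(a;U_*)=\tfrac a2\big(1,e^{-\zeta_*/2},0\big)+\tfrac12G(a^-)(-1,1,0)+\Psi(a^-;\psi_*,\zeta_*,\varepsilon). \tag{2.1}
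$$

The shock relations give the following facts on bounded sets, for small $\varepsilon$.

- $\Psi(s;\cdot)$ is smooth and vanishes to third order at $s=0$.
- $\Psi=0$ when $\varepsilon=\zeta_*=0$, and $\Psi$ is independent of $\psi_*$ when $\varepsilon=0$.
- The third component of $\Psi$ is $-H$, where $H=\varepsilon(\sinh\tau-\tau)+O(\varepsilon^2\tau^3)\asymp\varepsilon s^3$.
- The shock speed is $\sqrt{c_-c_+}+O(\varepsilon a^2)$, and it lies strictly between $c_+$ and $c_-$. Here $c_\mp$ are the left and right sound speeds.

### 2.1. Approximate solutions

Extend $v,\theta$ evenly and $u$ oddly to functions of period $2$. Sums over fronts are taken over one period unless a region is specified.

Let $1/h$ be a large integer, and let $u_L^h,u_R^h$ be the piston velocities sampled at the times $ih$. Put $J=2u_L^h$ at even integers, $J=-2u_R^h$ at odd integers, and $J=0$ elsewhere. We write $\dot\ell^h=u_R^h-u_L^h$.

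The approximate solution is piecewise constant and has two kinds of fronts.

- A *moving front* joins states related exactly by (2.1) or its reflection. A shock travels at its exact speed. A rarefaction front has strength at most $h^2$ and speed $\pm(\sqrt{c_-c_+}+h)$. The extra drift $h$ is used in Lemma 2.4.
- A *stationary front* joins arbitrary states, and there is one at each integer. For such a front we set
$$
\beta=[\zeta],\qquad d_3=[u]-J+[\psi],\qquad d_1=[u]-J-[\psi],\qquad d=|d_1|+|d_3| .
$$
We call $d$ its *defect*.

The fronts change at three kinds of events.

- *Merger.* Two fronts of one family, with strengths $a,b$, become one front of strength $a+b$.
- *Crossing.* A moving front meets a front of the other family or a stationary front. All moving fronts keep their strengths.
- *Release.* At each time $ih$ we update $J$. We then solve the Riemann problem at every stationary front, leaving $[u]=J$ and $[p]=0$ at that point. Rarefactions are split into fronts of strength at most $h^2$.

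At a merger or crossing, each outgoing moving front is determined by its strength and by the outer state ahead of it. The remaining jump is placed in a stationary front at the point of the event. The scheme starts with a release applied to a symmetric sampling of the data. Values at event times are taken after the event.

As usual [3], we perturb the speeds symmetrically, by at most $h|a|$, so that only two fronts meet at a point and none meet at a release time. The one exception is that a front meets its mirror image at an integer. We count this as three successive crossings.

Adjacent rarefaction fronts of one family diverge, so they never merge, and the bound $h^2$ persists. Between releases the number of moving fronts does not increase, and stationary fronts are created only when two moving fronts meet. Hence each time step contains finitely many events.

We regard a moving front of strength $a$ as carrying *particles* of total mass $|a|$ and of the sign of $a$. Particles are born only at releases. At a merger with $ab<0$, a mass $\min(|a|,|b|)$ of each sign dies. On the line, two particles meet at most once, and a particle crosses each vertical line at most once. We let $\omega_x(I)$ be the mass that crosses the point $x$ during the time set $I$.

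Define

$$
N=\sum_{\rm moving}a^-+\sum_{\rm stat}(d_1^-+d_3^-),\qquad P=\sum_{\rm moving}a^++\sum_{\rm stat}(d_1^++d_3^+),
$$

and put $V=N+P$ and $D=\sum_{\rm moving}(a^-)^3$. For a fixed $T$, let $\bar\beta(x)$ be $|\beta(0,x)|$ plus the sum of the absolute changes of $\beta$ at $x$ during $(0,T]$. Put $B=\sum_x\bar\beta(x)$.

Throughout this section we assume (1.3) and the a priori bounds

$$
N\le M_1,\qquad |u|+|\psi|\le M_2,\qquad |\zeta|\le\lambda,\qquad B\le\lambda\qquad\text{on }[0,T], \tag{2.2}
$$

where

$$
\delta\le\lambda\le\lambda_0,\qquad h(T+1)\le\delta . \tag{2.3}
$$

The constants $M_1,M_2$ depend only on $M$ and are fixed in Section 3. The constant $\lambda_0=\lambda_0(M)$ will be decreased finitely many times. No implied constant depends on $\lambda$, $h$ or $T$.

By (2.1), a moving front has $2[u]=a-g$ with $0\le g\le a^-$. Since the jumps of $u$ sum to zero over a period,

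$$
N+4\dot\ell^h\le P\le2N+4\dot\ell^h . \tag{2.4}
$$

In particular $V\lesssim1$.

**Lemma 2.1.** *Assign to each event the weight $q$ given below. Then $\beta$ changes by $O(\varepsilon q)$ at each event, and the following hold.*

1. *At a merger of 3-fronts, $q=|ab|(|a|+|b|)$. The new stationary front has $d_3=O(\lambda q)$ and $d_1=\Gamma+O(\lambda q)$, where*
$$\Gamma=G((a+b)^-)-G(a^-)-G(b^-)=O(q).$$
*If $a,b<0$, then $\Gamma\ge0$. If $ab<0$, then $-\rho_0\min(|a|,|b|)\le\Gamma\le0$.*
2. *At a crossing of two moving fronts, $q=|ab|(a^2+b^2)$, and the defect created is $O(\varepsilon q)$.*
3. *At a crossing of a stationary front, $q=|a|^3(|\beta|+d)$, and $d_1,d_3$ change by $O(|a|(|\beta|+\varepsilon d))$.*
4. *At a release with outgoing strengths $a_1,a_3$, we put $q=(a_1^-)^3+(a_3^-)^3$. Then $|a_1|+|a_3|\lesssim d$, and*
$$a_3=d_3+G(a_1^-)+O(\lambda d),\qquad a_1=d_1+G(a_3^-)+O(\lambda d).$$

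*Proof.* By (2.1),

$$
|\Phi(a;U)-\Phi(a;U')|\lesssim\varepsilon|a|^3|\psi-\psi'|+|a|\,|\zeta-\zeta'| .
$$

The third components differ by $O(\varepsilon|a|^3(|\psi-\psi'|+|\zeta-\zeta'|))$. This proves part 3. Across a moving front of strength $b$, we have $[\psi]=O(b)$ and $[\zeta]=O(\varepsilon b^3)$. This proves part 2.

In part 1, the stored jump is $\Phi(a;U_*)+\Phi(b;U_*)-\Phi(a+b;U_*)+O(\varepsilon q)$, where $U_*$ is the right state. The linear part of (2.1) cancels. If $f(0)=0$ and $|f''(s)|\le C|s|$, then $|f(a+b)-f(a)-f(b)|\le Cq$. Apply this to $G$, $\Psi$ and $H$ as functions of $a$. The signs of $\Gamma$ follow from convexity and $0\le G'\le\rho_0$.

For part 4, first let $\varepsilon=0$ and $\zeta=0$. The map

$$
(a_1,a_3)\mapsto\big(a_1-G(a_3^-),\,a_3-G(a_1^-)\big)
$$

is proper and has positive Jacobian, so it is a diffeomorphism of $\mathbb R^2$. Hence the Riemann problem is solvable for bounded defects and small $\lambda_0$. Adding the jumps (2.1) gives the two identities with error $O(\lambda(|a_1|+|a_3|))$. Since $\rho_0<1$, we get $|a_1|+|a_3|\lesssim d$. Only the released shocks change $\beta$. ∎

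### 2.2. Basic estimates

For a stationary front and a time step, let $d^*$ be its largest defect during the step, including the update of $J$ at the end. Let $\xi$ be the defect produced at that point during the step by this update and by encounters of two moving fronts.

No particle is born inside a step, so $\omega_x(\text{step})\lesssim1$. Lemma 2.1 and Gronwall's inequality give

$$
d^*\lesssim\xi+\bar\beta(x)\,\omega_x(\text{step}). \tag{2.5}
$$

For a time interval $I$ we use three quantities:

- $\Delta(I)$ is the sum of all $d^*$ in $I$;
- $X(I)$ is the mass of negative particles that die in $I$;
- $\pi(I)$ is the sum of the variations of $u_L^h$ and $u_R^h$ on $I$.

The mass born in $I$ is $O(\Delta(I))$. We also set

$$
F=N-\tfrac14(1-\rho_0)P .
$$

**Lemma 2.2.** *There is $c_0>0$ such that the following holds. Let $I=(t_0,t_0+L]$, with integers $t_0\ge0$ and $1\le L\le c_0/\lambda$. Then, for $t\in I$ with $t\le T$,*

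$$
N(t)\le N(t_0)+4\pi(I)+C\lambda L, \tag{2.6}
$$

$$
F(t)+C^{-1}(X+\Delta)((t_0,t])\le F(t_0)+C\pi(I)+C\lambda L\sup_{[t_0,t]}V, \tag{2.7}
$$

$$
\sup_{[t_0,t]}V+(X+\Delta)((t_0,t])\lesssim F(t_0)^++\pi(I)+1/L . \tag{2.8}
$$

*Proof.* Consider a unit time interval, and let $\mu$ be the mass of the particles alive at some time in it. Then $\omega_x\lesssim\mu$ on this interval.

If two particles meet in the interval, then both were alive, at a bounded distance, when the younger one first appeared in it. Since $V\lesssim1$, the sum of $|ab|$ over all encounters of moving fronts is $O(\mu)$. It follows that all error terms of Lemma 2.1 on $(t_0,t]$ add up to $O(\mathcal R)$, where

$$
\mathcal R=\lambda\big(L\sup V+\Delta\big).
$$

Let $\Gamma_+$ be the sum of $\Gamma$ over the mergers of two shocks. The updates of $J$ change $N$ and $P$ by at most $4\pi(I)$. Apart from errors, a release neither increases $N$ nor decreases $P$, because $G\ge0$. Lemma 2.1 and (2.5) therefore give

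$$
\begin{aligned}
N(t)+(1-\rho_0)X&\le N(t_0)+4\pi+C\mathcal R,\\
P(t)&\ge P(t_0)-X+\Gamma_+-4\pi-C\mathcal R,\\
\Delta&\lesssim X+\Gamma_++\pi+\mathcal R .
\end{aligned}
$$

Combining these inequalities and absorbing $\lambda\Delta$ proves (2.7).

Since $\ell$ is bounded, the mean of $\dot\ell^h$ over $I$ is $O(1/L)$. Hence

$$
|\dot\ell^h|\lesssim\pi(I)+1/L\qquad\text{on }\bar I. \tag{2.9}
$$

By (2.4), $V\le6F+10|\dot\ell^h|$. So (2.7) implies (2.8) if $c_0$ is small. Then $\mathcal R\lesssim\lambda L$, and (2.6) follows. ∎

In particular, the mass of all particles alive in $I$ is bounded by a constant times the right side of (2.8). Also, $\Delta\lesssim1$ on every unit interval.

**Lemma 2.3.** *For $t\le T$,*

$$
\Big|\int_0^1v\,dx-\ell(t)\Big|+\Big|\int_0^1\zeta\,dx\Big|+\varepsilon\int_0^tD\,ds\lesssim\delta . \tag{2.10}
$$

*Proof.* Write the energy equation as $(\theta+\varepsilon u^2/2)_t+\varepsilon(pu)_x=0$. The error in the jump conditions is $O(h|a|)$ at a moving front and $O(d)$ at a stationary front. The boundary values of $u$ differ from $u_L^h,u_R^h$ by $O(d)$. The time integral of all these errors is at most

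$$
Ch\big(T+\Delta((0,T])\big)\lesssim h(T+1). \tag{2.11}
$$

By (2.3), this proves the bound for $\int v$.

Put $\mathcal E=\int_0^1\big(\theta+\tfrac\varepsilon2(u-u_L^h)^2\big)dx$. Up to the same errors, the energy and momentum equations give

$$
\dot{\mathcal E}=-\varepsilon\,p(t,1-)\,\dot\ell^h
$$

between release times. The jumps of $\mathcal E$ at release times sum to $O(\varepsilon)$. Thus $\mathcal E\le1+C\delta$, and Jensen's inequality yields

$$
\gamma\int_0^1\zeta\,dx\le\ln\mathcal E+\varepsilon\ln\int_0^1v\,dx\le C\delta .
$$

On the other hand, $|\zeta|\lesssim\delta$ initially. The derivative of $\int_0^1\zeta\,dx$ is the sum of $|\dot x|H$ over the shocks, and this sum is comparable to $\varepsilon D$. ∎

### 2.3. Spreading of rarefaction fronts

For two Lipschitz curves $y_-(t)<y_+(t)$, define the width

$$
W=\int_{y_-}^{y_+}\varphi\,dx,\qquad \varphi=c^{-1/2}.
$$

Differentiate $W$, and write the difference of the two boundary values of $(c+h)\varphi$ as a sum of jumps. A front of speed $\dot x$ between the curves then contributes

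$$
[(c+h)\varphi]-\dot x[\varphi]=[\sqrt c\,]\Big(1+\frac{\dot x-h}{\sqrt{c_-c_+}}\Big).
$$

For a 3-front this equals $\kappa a$ with $\kappa\asymp1$. For a 1-front the last factor is $O(\varepsilon+h)$, even if the front is a strong shock. For a stationary front the contribution is $O(|\beta|+d)$. Hence, for almost every $t$,

$$
\dot W=\sum_{\text{3-fronts}}\kappa a+\Big[\varphi\,(\dot y-c-h)\Big]_{y_-}^{y_+}+O(\mathsf e), \tag{2.12}
$$

where

$$
\mathsf e=\lambda\sum_{\text{1-fronts}}|a|+\sum_{\rm stat}(|\beta|+d).
$$

The sums run over the fronts strictly between the curves, and the boundary values are taken from inside. We write $E=\int\mathsf e\,dt$.

A *separator* is a curve drawn backward in time from a point that lies on no front. It obeys these rules.

- Away from 3-fronts it solves $\dot y=c$. By the shock inequalities it cannot run into a 3-shock.
- It can run into a 3-rarefaction front only from the left. It then follows that front and is regarded as lying on its left.
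- At a merger it stays to the left of both incoming fronts.
- At the birth point of the front it follows, it resumes $\dot y=c$.

Separators do not cross each other, no 3-particle crosses a separator, and $\dot y-c=O(h)$ on both sides. A *tube* is the region between two separators, together with the 3-particles that lie between them.

**Lemma 2.4.** *Consider a tube, or a whole period, on $[t_0,t_0+L]$. Let $\mathcal X$ be the mass of its 3-particles that are born or die in this interval. Then the mass of its positive 3-particles at time $t_0+L$ is at most*

$$
C\Big(\mathcal X+\frac{W(t_0)+W(t_0+L)+E}{L}+h^2\Big).
$$

*Proof.* Call a 3-particle *permanent* if it lives throughout the interval. The permanent positive particles travel on disjoint curves, each carrying mass at most $h^2$. Along these curves, $\dot y-c-h=O(h^2)$ on both sides.

Group consecutive curves into blocks whose permanent mass lies between $\Lambda h^2$ and $(\Lambda+1)h^2$, where $\Lambda$ is a large constant. A mass of at most $\Lambda h^2$ is left over.

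The open strips between the first and last curves of the blocks are disjoint, and each particle visits at most one of them. So at most $\mathcal X/h^2$ strips are visited by a non-permanent mass of $h^2$ or more. Consider any other strip.

*Case 1: the strip contains no permanent negative particle.* At all times it contains positive mass at least $(\Lambda-2)h^2$ and negative mass at most $h^2$. If $\Lambda$ is large, (2.12) gives $\dot W\ge h^2-C\mathsf e$ for this strip.

*Case 2: the strip contains a permanent negative particle.* Let $y_+$ be the path of the leftmost one, and let $y_-$ be the nearest permanent positive curve on its left. These curves never meet, and only non-permanent particles lie between them. Since $y_+$ follows shocks, $\dot y_+\le c$ on its left side. Thus (2.12) gives, for the region between $y_-$ and $y_+$,

$$
\dot W\le Ch^2-C^{-1}h+C\mathsf e\le-h^2+C\mathsf e .
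$$

In both cases, the strip satisfies $Lh^2\le W(t_0)+W(t_0+L)+CE$. Summing over the strips bounds the number of blocks, and the lemma follows. ∎

### 2.4. Uniform bounds for the sound waves

**Lemma 2.5.** *After $c_0$ is decreased, there is $\rho\in(0,1)$, depending only on $M$, such that every interval $I\subset(0,T]$ as in Lemma 2.2 satisfies*

$$
F(t_0+L)^+\le\rho\,F(t_0)^++C\big(\pi(I)+1/L\big). \tag{2.13}
$$

*Proof.* Apply Lemma 2.4 to a whole period, for both families. Here $W\lesssim1$, $\mathcal X\lesssim X+\Delta$, and $E\lesssim\lambda L+h\Delta\lesssim1$. There are no defects after the release at $t_1=t_0+L$. Therefore

$$
P(t_1)\lesssim X+\Delta+1/L .
$$

By (2.4) and (2.9), this gives $F(t_1)\le N(t_1)\lesssim X+\Delta+\pi(I)+1/L$. Insert (2.7) and then (2.8) to obtain

$$
F(t_1)\le C'\big(F(t_0)-F(t_1)\big)+C\lambda L\,F(t_0)^++C\big(\pi(I)+1/L\big).
$$

If $Cc_0\le\frac12$, then (2.13) holds with $\rho=(C'+\frac12)/(C'+1)$. ∎

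Put $I_j=(jL,(j+1)L]$. Iterating (2.13) and using (2.8), we find that both $\sup_{I_j}V$ and the mass alive in $I_j$ are at most

$$
C\Big(\rho^j+\sum_{i\le j}\rho^{j-i}\pi(I_i)+\frac1L\Big). \tag{2.14}
$$

The first two terms have a bounded sum over $j$.

**Corollary 2.6.** *For each $\eta\in(0,1]$ there are $L\ge4$ and $C_\eta$ such that, if $\lambda L\le c_0$, the mass alive in $I_j$ exceeds $\eta$ for at most $C_\eta$ indices $j$. Moreover, if $\lambda_0$ is small, then*

$$
N(t)\le\max(1,N(0))+4M+1\qquad\text{on }[0,T]. \tag{2.15}
$$

*Proof.* The first claim follows from (2.14) with $L$ a large multiple of $1/\eta$.

For the second, take $\eta=1$ and $t\in I_j$. Let $j_0\le j$ be the last index with $N(j_0L)\le1$, and let $j_0=0$ if there is none. Then $j-j_0\lesssim1$. Apply (2.6) on $I_{j_0},\dots,I_j$. ∎

### 2.5. Estimates on the cubic terms

Let $Z_n$ be the sum of the weights $q$ of the events in $(n,n+1]\cap(0,T]$. Our aim is to bound $\sum_nZ_n$.

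We use a large integer $k$, the number $K=k^2$, and a small $\eta$ with $\eta K\ll1$. We assume $\lambda\le\eta$. Until $k$ and $\eta$ are fixed, implied constants do not depend on them.

For a finite measure $\omega$ on the time axis, define

$$
\langle\omega\rangle=\sup\big\|\big(\omega(I_i)-K|I_i|\big)^+\big\|_3 ,
$$

where the supremum is over finite families of disjoint compact intervals.

**Lemma 2.7.** *Let $\omega_j$ be finitely many nonnegative measures with $\sum_j\omega_j\le\omega$. Suppose that $\omega_j$ is carried by a compact interval of length at most $l_j$. Then*

$$
\big\|\big(\omega_j(\mathbb R)-Kl_j\big)^+\big\|_3\le\langle\omega\rangle .
$$

*Proof.* Keep only the indices with $e_j=\omega_j(\mathbb R)-Kl_j>0$. Let $O$ be a component of the union of their intervals. The $e_j$ belonging to $O$ have sum at most $\omega(O)-K|O|$. Now use $\sum e_j^3\le(\sum e_j)^3$ in each component. ∎

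Set

$$
Q_n=\sup_x\big\langle\omega_x|_{(n,n+1]}\big\rangle,\qquad Y_n=Q_n^3+Z_n,\qquad \pi_n=\pi((n,n+1]).
$$

By Lemma 2.2, $Y_n\lesssim1$. A star denotes the sum over the indices $n-1,\dots,n+2$. Minkowski's inequality gives $\langle\omega_x|_{(n-1,n+3]}\rangle\le Q^*$.

Call $n$ *quiet* if $1\le n\le T-3$ and the mass alive in $[n-1,n+3]$ is at most $\eta$ per period. In that case $Z^*\lesssim\eta^3$, and $(\psi,\zeta)$ oscillates by $O(\eta)$ in this time strip. Consequently, the coefficients in (2.12) satisfy $\kappa=\bar\kappa+O(\eta)$ for a single constant $\bar\kappa\asymp1$.

**Lemma 2.8.** *Let $n$ be quiet, and let $t_1\in(n+2,n+3)$ be a time without events. Consider finitely many disjoint tubes on $[n-1,t_1]$, all lying within a bounded number of periods. Suppose that the $j$-th tube satisfies one of the following conditions.*

- *(a) $W_j(t_1)\lesssim h$, and at time $t_1$ the tube contains at most one 3-front. Its strength is $\pm l_j$, with $l_j=0$ if there is none.*
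- *(b) $W_j(t')\lesssim l_j$ for some $t'\in[n,n+1]$.*

*Let $m_j$ be the mass of its 3-particles that are alive at some time in $[n,t_1]$. Then $m_j\le C_3k\,l_j+m_j'$, where $C_3$ depends only on $M$ and*

$$
\|m'\|_3\lesssim R_n:=\Big(k\eta+\frac1k\Big)Q^*+k(Z^*+\pi^*)+k^2h^{2/3}.
$$

*Proof.* For the $j$-th tube, let $w_j=\sup W_j$, and let $S_j$ be the mass of the 3-particles born in it. Let $A_j$ be the time integral of the mass of its 3-particles and of the 1-particles in its interior.

*Step 1: the error terms.* The tube meets each vertical line in a time interval of length $O(w_j)$. For fixed $x$, apply Lemma 2.7 to the parts of $\omega_x$ that belong to the different tubes. Integrate over the bounded range of $x$ and use Minkowski's inequality. Since the fronts move with speeds comparable to $1$, we obtain

$$
A_j\lesssim Kw_j+\alpha_j,\qquad \|\alpha\|_3\lesssim Q^* . \tag{2.16}
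$$

By Lemma 2.1 and (2.5), the mass released at $(ih,x)$ is $O(\xi+\bar\beta(x)\omega_x(\text{step}))$. Each tube receives a fraction of this mass. Give that tube the same fraction of the restriction of $\omega_x$ to the step. For fixed $x$, the measure given to the $j$-th tube is then carried by an interval of length $O(w_j+h)$.

Apply Lemma 2.7 again, multiply by $\bar\beta(x)$, and sum over $x$. Since $B\le\lambda$ and $\sum\xi\lesssim Z^*+\pi^*$, we find

$$
S_j\lesssim\lambda K(w_j+h)+s_j,\qquad \|s\|_3\lesssim\lambda Q^*+Z^*+\pi^* .
$$

Also $E_j\lesssim\lambda A_j+\lambda w_j+h$, because the time integral of all defects is $O(h)$. Hence the quantity $\mathcal G_j:=S_j+E_j+\eta A_j+h$ satisfies

$$
\mathcal G_j\lesssim\eta Kw_j+Kh+g_j,\qquad \|g\|_3\lesssim\eta Q^*+Z^*+\pi^* . \tag{2.17}
$$

*Step 2: the width.* We drop the index $j$. Let $\Sigma(t)$ be the signed sum of the 3-strengths in the tube. Mergers and crossings preserve this sum, so $\Sigma(t)=\Sigma(t_1)+O(S)$.

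The boundary terms in (2.12) are $O(h)$, and a front lying on a separator has strength at most $h^2$. Therefore

$$
W(t)=W(t_1)-\bar\kappa\,(t_1-t)\,\Sigma(t_1)+O(\mathcal G)\qquad\text{on }[n-1,t_1]. \tag{2.18}
$$

In particular, $|\Sigma(t)|\lesssim w+\mathcal G$.

In case (a), (2.18) gives $w\lesssim l+\mathcal G$ directly. In case (b), $W$ is nonnegative and is affine up to $O(\mathcal G)$. It is $O(l)$ at a time whose distance from both ends is at least $1$. So again $w\lesssim l+\mathcal G$. Since $\eta K$ is small, (2.17) now yields

$$
w+\mathcal G\lesssim l+Kh+g. \tag{2.19}
$$

*Step 3: the mass.* At time $n-\frac12$, the mass in the tube exceeds its value at any earlier time by at most $S$. Averaging over $[n-1,n-\frac12]$ shows that the mass alive in $[n-\frac12,n]$ is $O(A+S)$.

Divide $[n-\frac12,n]$ into $k$ equal parts. In one of them, the mass that dies is $O((A+S)/k)$. By Lemma 2.4, the positive mass at the end of that part is $O(k(w+\mathcal G)+A/k)$. The total mass at that time is twice the positive mass minus $\Sigma$, and later it grows by at most $S$. Using (2.16), (2.19) and $K=k^2$, we get

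$$
m_j\lesssim k(w_j+\mathcal G_j)+A_j/k\lesssim k\,l_j+k\,g_j+\alpha_j/k+k^3h .
$$

The last term may be replaced by $\min(k^3h,m_j)$. Since $\sum_jm_j\lesssim1$, this sequence has $\ell^3$ norm $O(k^2h^{2/3})$. ∎

**Lemma 2.9.** *If $\lambda_0$ is small, then*

$$
\sum_nZ_n\lesssim1+\int_0^TD\,dt .
$$

*Proof.* Let $n$ be quiet, and let $t_1$ be as in Lemma 2.8. At time $t_1$, cut the line periodically into intervals of length at most $h$, each containing at most one 3-front. We call the resulting tubes *cells*. They satisfy condition (a), and $\sum l_j^3\lesssim D(t_1)+h^4$. So their masses obey

$$
\|m\|_3\lesssim kD(t_1)^{1/3}+R_n. \tag{2.20}
$$

We first bound $Z_n$. Fix a cell, and recall that two particles meet at most once.

- The mergers and the released shocks in the cell have total weight $O(m_j^3)$.
- Over its crossings with 1-fronts of strength $b$, we have $\sum|a|^3|b|\le m_j^2\sum|ab|\lesssim m_j^3$.
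- Over its crossings with a given stationary front, $\sum|a|^3\le m_j^3$. Also $\sum_x\sup_t(|\beta|+d)\lesssim1$.

Adding the same bounds for the other family gives

$$
Z_n\lesssim k^3D(t_1)+R_n^3 .
$$

We next bound $Q_n$. Fix $x$ and disjoint compact intervals $I_i\subset[n,n+1]$. Consider the cells whose two separators both cross $x$ during $I_i$. If there are any, they form a tube that satisfies condition (b) with $l_i=|I_i|$. These tubes are disjoint for different $i$.

At most two further cells carry 3-particles across $x$ during $I_i$. A given cell contributes at most $m_j$ to all the intervals together. So these further contributions form a sequence of $\ell^3$ norm $O(\|m\|_3)$.

Take $k\ge2C_3$, so that $C_3k\le K/2$. Apply Lemma 2.8 to the tubes just formed, use (2.20), and add the two families. This gives

$$
Q_n\lesssim kD(t_1)^{1/3}+R_n .
$$

Since $(Z^*)^3\lesssim\eta^6Z^*$ and $(\pi^*)^3\lesssim\pi^*$, we have proved that

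$$
Y_n\le C\Big(k\eta+\frac1k\Big)^3Y^*+Ck^6\big(D(t_1)+\pi^*+h^2\big).
$$

Now fix $k$, and then $\eta$, so that the coefficient of $Y^*$ is at most $\frac18$. Average over $t_1\in(n+2,n+3)$ and sum over the quiet $n$.

By Corollary 2.6, applied with $\eta/2$, only $O(1)$ indices are not quiet, and each of them has $Y_n\lesssim1$. Hence

$$
\sum_nY_n\le\frac12\sum_nY_n+C\Big(1+\int_0^TD\,dt+h^2T\Big).
$$

The sums are finite, and $h^2T\le1$ by (2.3). ∎

### 2.6. Uniform bounds for the thermal variable

**Lemma 2.10.** *There is a constant $C_4$, depending only on $M$, such that $B+|\zeta|\le C_4\delta$ on $[0,T]$.*

*Proof.* Initially $\sum|\beta|\lesssim\delta$. By Lemmas 2.1, 2.9 and 2.3,

$$
B\lesssim\delta+\varepsilon\sum_nZ_n\lesssim\delta+\varepsilon\int_0^TD\,dt\lesssim\delta .
$$

Therefore $\mathrm{TV}(\zeta)\lesssim B+\varepsilon V\lesssim\delta$. The mean of $\zeta$ is $O(\delta)$ by (2.10). ∎

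## 3. Proof of Theorems 1.1 and 1.2

We first close the a priori bounds and pass to the limit. We then derive the large-time estimates.

### 3.1. Global solvability

By (1.3), the total defect of the sampled data is at most some $M_0\ge1$ that depends only on $M$. After the first release, $N(0)\le M_0+1$. Put

$$
M_1=M_0+8M+3 .
$$

Suppose that (2.2) holds up to some time. Then (2.15) improves its first bound to

$$
N\le M_0+4M+2 .
$$

By (2.4), $V\le3M_1+4M$. For small $\lambda_0$, each moving front has $|[u]|+|[\psi]|\le3|a|$. Thus $\mathrm{TV}(u,\psi)$ is bounded in terms of $M$ alone, with a bound that does not involve $M_2$.

The function $u$ is odd, and the mean of $v$ lies in $[1/(2M),2M]$ by (2.10). Consequently $|u|+|\psi|\le M'$, where $M'$ does not involve $M_2$ either.

Now consider the next event. We count all updates and releases at one time as a single event. By Lemma 2.1:

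- $N$ increases by at most $4M+C\lambda\le4M+1$;
- the new states differ from old ones by at most a constant $M''$, which is determined by $M$ and $M_1$;
- $B$ and $\sup|\zeta|$ increase by at most $C_5\varepsilon$.

We choose the constants in the following order. First let $M_2=M'+M''$. Next fix $\lambda_0$ as required above and in Section 2. Finally put

$$
C_2=1+C_4+C_5,\qquad \lambda=C_2\delta,\qquad \delta_0=\lambda_0/C_2 .
$$

By Lemma 2.10, the bounds (2.2) still hold after the event. They hold after the first release for the same reasons. Induction over the finitely many events shows that the approximate solution exists and satisfies (2.2) up to the time $\delta/h-1$. This time tends to infinity as $h\to0$.

The approximate solutions have uniformly bounded variation and are uniformly Lipschitz in time with values in $L^1$. By Helly's theorem, a subsequence converges in $C([0,T];L^1)$ for every $T$.

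By (2.11), the limit satisfies (1.1) in distributions. The first equation also holds for test functions that do not vanish at $x=0,1$, with boundary terms given by $u_L$ and $u_R$. Since $u(t,\cdot)$ has bounded variation, this gives the boundary traces in (1.2).

In each approximate solution, $\zeta$ is nondecreasing in $t$. Hence $\zeta_t\ge0$ in the limit. Finally, $\theta=e^\zeta p^{\varepsilon/\gamma}$, so (1.5) follows from (2.2), Lemma 2.10 and the lower semicontinuity of the total variation.

### 3.2. Large-time behavior

On $(0,1)$, the approximate solutions satisfy $\mathrm{TV}(u,p)\lesssim V$.

Use (2.14) with $L=\lfloor c_0/\lambda\rfloor$. The number $\pi(I_i)$ is at most the variation of the true piston velocities on $\bar I_i$, and these variations are summable. So the first two terms of (2.14) tend to zero as $j\to\infty$, uniformly in $h$. Passing to the limit gives

$$
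\limsup_{t\to\infty}\mathrm{TV}(u,p)(t)\lesssim1/L\lesssim\delta .
$$

If the pistons are at rest, then $\pi=0$. Choose $r>1$ with $r\rho<1$. Apply (2.13) on consecutive intervals $(t_j,t_{j+1}]$, starting from $t_0=0$, with lengths

$$
L_j=\min\big(\lceil r^j\rceil,\lfloor c_0/\lambda\rfloor\big).
$$

This gives $F(t_j)^+\lesssim r^{-j}+\lambda$. By (2.8), $V\lesssim r^{-j}+\lambda$ on $[t_j,t_{j+1}]$. Since $1+t_{j+1}\lesssim r^j$, we obtain (1.6). This proves Theorem 1.1.

For Theorem 1.2, run the scheme on the circle, without the symmetric extension and with $J=0$. Then $\pi=0$ and $\dot\ell^h=0$. The symmetry of the solution was used only to obtain the boundary conditions and to bound the mean of $u$. That mean is now conserved up to the error (2.11). In Lemma 2.3 we take $u_L^h=0$, and there are no boundary terms. All other steps are unchanged. ∎
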